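\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}{Fact}
\newtheorem*{theoremb}{Theorem 1.b}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Weakly mixing potentials]{Purely absolutely continuous spectrum for weakly mixing potentials on the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
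We construct a minimal, uniquely ergodic and weakly mixing potential whose discrete Schr\"odinger operator almost surely has purely absolutely continuous spectrum. This disproves the weak Kotani--Last conjecture on the lattice. The laws of such potentials are dense among the laws of bounded stationary sequences.
\end{abstract}

\maketitle

\section{Introduction}

To a bounded real sequence $V=(V_n)_{n\in\Z}$, called the \textbf{potential}, one attaches the \textbf{discrete Schr\"odinger operator}
\[
(H_Vu)_n=u_{n+1}+u_{n-1}+V_nu_n,\qquad u\in\ell^2(\Z).
\]
Its spectrum is \textbf{purely absolutely continuous} if the spectral measure of every vector is absolutely continuous, and it has an \textbf{absolutely continuous component} if this holds for some non-zero vector. The potential is \textbf{almost periodic} if its translates form a relatively compact subset of $\ell^\infty(\Z)$.

An \textbf{ergodic potential} is a random sequence $V_n=f(T^nx)$, where $T$ is a homeomorphism of a compact metric space $\X$, the function $f:\X\to\R$ is continuous, and $x$ is distributed according to an ergodic measure $\nu$. The map $T$ is \textbf{minimal} if all its orbits are dense, \textbf{uniquely ergodic} if $\nu$ is its only invariant probability measure, and \textbf{weakly mixing} if its only eigenfunctions in $L^2(\nu)$ are the constants. When $T$ has these three properties and $f$ is not constant, none of the sequences $(f(T^nx))_{n\in\Z}$ is almost periodic.

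The classical ergodic potentials with absolutely continuous spectrum are periodic, limit periodic \cite{AS} or quasi-periodic \cite{DS}. Kotani \cite{Ko} and Simon \cite{Si} proved that an absolutely continuous component forces the potential to be determined by its past, and Remling \cite{Re} gave a uniform version of this. Sodin and Yuditskii \cite{SY} deduced almost periodicity when the spectrum is purely absolutely continuous and is a homogeneous set. The \textbf{Kotani--Last conjecture} has two forms, see \cite{DLS}. The strong one says that an ergodic potential with an absolutely continuous component is almost periodic. The weak one draws this conclusion only when the spectrum is almost surely purely absolutely continuous.

Avila \cite{Av} disproved both forms for the operators $-d^2/dt^2+V$ on the real line. On the lattice, which is where the conjecture had been stated, he disproved the strong form: Theorem 2 of \cite{Av} gives a weakly mixing potential with an absolutely continuous component, but does not control the rest of the spectrum. Volberg and Yuditskii \cite{VY} obtained purely absolutely continuous counterexamples among Jacobi matrices, whose off-diagonal entries are allowed to vary. Further counterexamples on the real line are due to Damanik and Yuditskii \cite{DY}; see also You and Zhou \cite{YZ}.

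On the real line, and for Jacobi matrices, a non-constant periodic operator can be deformed continuously without changing its spectrum. For $H_V$ this is impossible, since only finitely many potentials of a given period share a spectrum. See VandenBoom \cite{Va} for further rigidity of this kind. As far as we know, the weak conjecture has remained open for discrete Schr\"odinger operators. Here we disprove it.

\begin{theorem}\label{thm: main}
There exist a minimal, uniquely ergodic and weakly mixing system $(\X,\nu,T)$ and a non-constant continuous $f:\X\to\R$ such that, for $\nu$-almost every $x$, the discrete Schr\"odinger operator with potential $(f(T^nx))_{n\in\Z}$ has purely absolutely continuous spectrum.

For every non-degenerate compact interval $I$, the laws of the $I$-valued potentials of this kind are weakly dense in the set of shift invariant probability measures on $I^\Z$.
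\end{theorem}

Thus the potential may be uniformly small, or may imitate a bounded i.i.d.\ sequence on a long window. Unlike Avila's theorem on the real line, ours concerns almost every $x$ and not every $x$, which is what the conjecture asks. Our examples are not strongly mixing.

The construction loosely resembles the one in the stable central limit theorem of Kosloff and Voln\'y \cite{KV}, which continues \cite{BD,Vo}. Their function is a series of layers $f_k-f_k\circ T^{d_k}$ on growing time scales. Each layer plants a finite array in the system and cancels its contribution after a delay, so that it does no harm on longer scales. Our layers also have two halves, with transfer matrices in place of sums, and we build the system together with them. The first half is a word which shifts the phase of a periodic background by one site. As in \cite{Av}, it is obtained by slow deformation, and it is transparent only at some of the energies. The second half is the delayed cancellation. At the other energies it cannot remove the reflection, but it cancels the change in transmission which occurs when the first half is moved. This makes the next layer transparent on nearly all of the new spectrum, so the energies spoiled at one step are recovered at the following one. The cancellation rests on Lemma \ref{lem: compensator}, which is the main new ingredient.

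\subsection{Organisation of the paper}
Section \ref{sec: construction} states Proposition \ref{prop: layer}, which adds one layer, and defines the potential. In Section \ref{sec: limit} we verify the spectral and dynamical properties of this potential. Proposition \ref{prop: layer} is proved in Section \ref{sec: layer}. Standard material on periodic operators and slowly varying matrix products is collected in an appendix.

\subsubsection{Notations}
A \textbf{word} of length $|w|=p$ is a vector $w=(w_0,\ldots,w_{p-1})\in\R^p$. We write $vw$ for concatenation, $w^L$ for $L$ copies of $w$, and $w^\infty$ for the sequence $(w_{n\bmod p})_{n\in\Z}$. The word $w+c$ is obtained by adding $c$ to every entry. The \textbf{cyclic shifts} of $w$ are the words $S^jw$, where $Sw=(w_1,\ldots,w_{p-1},w_0)$. A \textbf{window} is a block of consecutive entries, and words of equal length are compared in the maximum norm.

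The transfer matrix and its trace at the energy $E$ are
\[
A(w,E)=\begin{pmatrix}E-w_{p-1}&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-w_0&-1\\1&0\end{pmatrix},\qquad \Delta(w,E)=\tr A(w,E).
\]
We often omit $E$; for instance $A(vw)=A(w)A(v)$. A real $E$ is \textbf{elliptic} for $w$ if $|\Delta(w,E)|<2$ and \textbf{hyperbolic} if $|\Delta(w,E)|>2$. The set of elliptic energies is $\Omega(w)$. The group $\SL$ acts on the upper half plane by isometries of the hyperbolic metric $\dist$, of curvature $-1$. For $E\in\Omega(w)$, the fixed point of $A(w,E)$ is denoted by $m(w,E)$.

From now on $T$ is the left shift on $\R^\Z$, and $\nu_w$ is the uniform probability measure on the orbit of $w^\infty$.

\section{Periodic words and the construction of the potential}\label{sec: construction}

\subsection{Slidings of a word}
Let $\mu_x$ be the spectral measure of $H_x$ for the unit vector at the site $-1$. The \textbf{density of states} of a word $w$ is $\cN_w=\int\mu_x\,d\nu_w(x)$. For $M>0$ put
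\[
\ac_M(x)=\int_\R\min\left(\frac{d\mu_x}{dE},M\right)dE,\qquad \ac_M(w)=\int\ac_M(x)\,d\nu_w(x),
\]
where $d\mu_x/dE$ is the density of the absolutely continuous part. As $M\to\infty$, $\ac_M(x)$ increases to the mass of that part. By Fact \ref{fact: periodic}, $\ac_M(w)$ increases to $1$.

A \textbf{sliding} of $w$ is a continuous path $\gamma:[0,1]\to\R^{|w|}$ with $\gamma(0)=w$ and $\gamma(1)=Sw$. We set
\[
\G(\gamma)=\bigcap_{0\leq t\leq1}\Omega(\gamma(t)),\qquad \loss(\gamma)=1-\cN_w(\G(\gamma)).
\]
By compactness, $\G(\gamma)$ is open, and each of its compact subsets lies in $\G(\Gamma)$ for every path $\Gamma$ which is uniformly close enough to $\gamma$.

\subsection{Adding a layer}
The following is the inductive step. Note that the bound in (c) does not involve $\loss(\gamma)$.

\begin{proposition}\label{prop: layer}
Let $w$ be a word of length $p\geq2$, let $\gamma$ be a sliding of $w$ and let $\eta>0$. There exist a word $Y$, an integer $L\geq1$ and a sliding $\gamma'$ of $w'=Yw^L$ with the following properties.
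\begin{itemize}
\item[(a)] $|Y|\equiv-1\pmod p$ and $p\leq|Y|\leq\eta|w'|$.
\item[(b)] Every $\gamma'(t)$ is a cyclic shift of a word which ends with $w^L$. Every window of length $p$ in $\gamma'(t)^\infty$ is within $\eta$ of a cyclic shift of some $\gamma(s)$.
\item[(c)] $\loss(\gamma')\leq\eta$.
\item[(d)] $\ac_M(w')\geq\ac_M(w)-\loss(\gamma)-\eta$ for every $M>0$.
\end{itemize}
\end{proposition}

\subsection{Definition of the potential}
Let $W_1$ be any non-constant word and let $\gamma_1$ be the straight segment from $W_1$ to $SW_1$. Fix positive numbers $\eta_k$ with sum less than $1$, and write $\delta_k=\sum_{j\geq k}\eta_j$. Applying Proposition \ref{prop: layer} to $(W_k,\gamma_k,\eta_k)$ for $k=1,2,\ldots$ gives words
\[
W_{k+1}=Y_kW_k^{L_k}
\]
with slidings $\gamma_{k+1}$. Put $p_k=|W_k|$ and $\nu_k=\nu_{W_k}$. By part (b), all entries of these words lie in the closed $\delta_1$-neighbourhood $I_0$ of the interval spanned by the entries of $W_1$.

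\begin{lemma}\label{lem: limit}
The measures $\nu_k$ converge weakly to a shift invariant measure $\nu$ on $I_0^\Z$. Moreover, for every $k$:
\begin{itemize}
\item[(a)] If a Borel set $U$ depends on $n$ consecutive coordinates, then $|\nu(U)-\nu_k(U)|\leq(2+n/p_k)\delta_k$.
\item[(b)] If $x$ is in the support of $\nu$, then every window of length $p_k$ in $x$ is within $\delta_k$ of a cyclic shift of some $\gamma_k(s)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the windows of length $n$ in $W_{k+1}^\infty$ which start in one of the first $L_k-\lceil n/p_k\rceil$ copies of $W_k$ in a stretch $W_k^{L_k}$. They have the same distribution as the windows of $W_k^\infty$. At most $|Y_k|+p_k+n$ starting points per period are left over. Since $p_k\leq|Y_k|\leq\eta_kp_{k+1}$, we get
\[
|\nu_{k+1}(U)-\nu_k(U)|\leq(2+n/p_k)\eta_k.
\]
So the finite dimensional marginals converge in total variation. This gives $\nu$ and part (a).

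By Proposition \ref{prop: layer}.(b) and induction on $l\geq k$, every window of length $p_k$ in any $\gamma_l(t)^\infty$ is within $\eta_k+\cdots+\eta_{l-1}$ of a cyclic shift of some $\gamma_k(s)$. Hence the condition in (b), which defines a closed set, holds $\nu_l$-almost surely for all $l\geq k$. Part (b) follows.
\end{proof}

Let $\X$ be the support of $\nu$ and let $f(x)=x_0$.

\begin{theoremb}
The system $(\X,\nu,T)$ is minimal, uniquely ergodic and weakly mixing, and $H_x$ has purely absolutely continuous spectrum for $\nu$-almost every $x$.
\end{theoremb}

This implies Theorem \ref{thm: main}. Indeed, the periodic measures are dense among the shift invariant probability measures on $I^\Z$ \cite{Pa}. After repeating and perturbing a word we may assume that it is non-constant and has entries in the interior of $I$. Take such a word for $W_1$. If $\delta_1$ is small, then $I_0\subset I$, and Lemma \ref{lem: limit}.(a) shows that $f$ is not constant on $\X$ and that $\nu$ is as close to $\nu_1$ as we wish.

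\section{Proof of Theorem 1.b}\label{sec: limit}

A uniquely ergodic homeomorphism whose invariant measure has full support is minimal. It is therefore enough to prove the following.

\begin{proposition}\label{prop: limit} $ $
\begin{itemize}
\item[(a)] $H_x$ has purely absolutely continuous spectrum for $\nu$-almost every $x$.
\item[(b)] $(\X,\nu,T)$ is weakly mixing.
\item[(c)] $(\X,T)$ is uniquely ergodic.
\end{itemize}
\end{proposition}

We begin with (c), which is the shortest and is used in (b).

\begin{proof}[Proof of Proposition \ref{prop: limit}.(c)]
Let $g$ be a continuous function of finitely many coordinates and let $x\in\X$. By Lemma \ref{lem: limit}.(b) and Proposition \ref{prop: layer}.(b), the window $(x_0,\ldots,x_{p_{k+1}-1})$ is within $\delta_{k+1}$ of a cyclic shift of a word ending with $W_k^{L_k}$. Since $L_kp_k/p_{k+1}\to1$ and $L_k\to\infty$,
\[
\frac1{p_{k+1}}\sum_{j=0}^{p_{k+1}-1}g(T^jx)=\int g\,d\nu_k+o(1)=\int g\,d\nu+o(1),
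\]
uniformly on $\X$. Integrating, we see that every invariant probability measure on $\X$ gives $g$ the same integral as $\nu$.
\end{proof}

\subsection{Proving Proposition \ref{prop: limit}.(a)}
By Fact \ref{fact: usc}, $\ac_M$ is bounded and upper semicontinuous on $I_0^\Z$. Parts (c) and (d) of Proposition \ref{prop: layer} then give, for $k\geq2$,
\[
\int\ac_M\,d\nu\geq\limsup_{l\to\infty}\ac_M(W_l)\geq\ac_M(W_k)-\sum_{j\geq k}(\eta_{j-1}+\eta_j).
\]
Let $M\to\infty$ and then $k\to\infty$. We find that the absolutely continuous part of $\mu_x$ has expected mass $1$, so $\mu_x$ is almost surely absolutely continuous. By shift invariance, the same holds almost surely for the unit vectors at all sites, and these span $\ell^2(\Z)$. \qed

\subsection{Proving Proposition \ref{prop: limit}.(b)}
The argument is that of Chacon \cite{Ch}. As $\nu$ is ergodic, it suffices to show that $F\circ T=\beta F$ and $|F|=1$ imply $\beta=1$. Fix $0<\varepsilon<1/6$, and choose a bounded function $g$ of finitely many coordinates with $\|F-g\|_{L^1(\nu)}\leq\varepsilon$. Then
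\begin{equation}\label{eq: eigen}
\|g\circ T^q-\beta^qg\|_{L^1(\nu)}\leq2\varepsilon\qquad\text{for all }q\in\Z.
\end{equation}

Let $q_k=p_k\lfloor L_k/2\rfloor$, so that $q_k/p_{k+1}\to1/2$. Two windows of $W_{k+1}^\infty$ at distance $q_k$ agree if they lie in the same stretch $W_k^{L_k}$. Since $p_{k+1}\equiv-1\pmod{p_k}$, two windows at distance $q_k-1$ agree if they lie in consecutive stretches. For windows of a fixed length, each of these situations occurs for a proportion $1/2+o(1)$ of the starting points. By Lemma \ref{lem: limit}.(a), applied with $k+1$ and $n=p_{k+1}$, we get for large $k$
\[
\nu\left(g\circ T^q=g\right)\geq\tfrac13\qquad\text{for }q\in\{q_k-1,q_k\}.
\]
The integral of $|g|$ over such a set is at least $1/3-\varepsilon\geq1/6$. So \eqref{eq: eigen} gives $|\beta^q-1|\leq12\varepsilon$ for two consecutive values of $q$. Hence $|\beta-1|\leq24\varepsilon$, and $\varepsilon$ was arbitrary. \qed

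\section{Proof of Proposition \ref{prop: layer}}\label{sec: layer}

Fix $w,p,\gamma,\eta$ as in the proposition, and $0<\kappa<1/100$ with $9\sqrt\kappa\leq\eta$.

Let $D=(D^z)_{0\leq z\leq1}$ be a continuous family of words of one length. We say that $D$ \textbf{joins} the word $u$ to the word $v$ if
\[
D^1v=uD^0.
\]
Here and below, superscripts on capital letters are values of $z$. If $D$ joins $u$ to $v$ and $B$ joins $v$ to $v'$, then $DB=(D^zB^z)_z$ joins $u$ to $v'$. A family which joins $v$ to itself is \textbf{mobile} over $v$. It describes an impurity which travels one period to the right in the background $v^\infty$.

A mobile family $D$ over $w$ is \textbf{admissible} if its length is congruent to $-1$ modulo $p$, every $D^z$ begins and ends with $w$, and every window of length $p$ in $D^z$ is within $3\kappa$ of a cyclic shift of some $\gamma(s)$.

Let $\lambda(v,E)$ and $\Pi(v,E)$ be the eigenvalue of $A(v,E)$ and its spectral projection described in Fact \ref{fact: periodic}.(d). For $E\in\Omega(w)$ and a word $u$ put
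\[
a(u,E)=\tr\big(\Pi(w,E)A(u,E)\big),\qquad d(u,E)=\dist\big(m(w,E),A(u,E)m(w,E)\big).
\]
One may think of $1/a$ as the transmission coefficient of $u$ in the background $w^\infty$. By Fact \ref{fact: disc} and the triangle inequality,
\begin{equation}\label{eq: a and d}
|a(u)|=\cosh\frac{d(u)}2,\qquad |d(uv)-d(u)|\leq d(v),
\end{equation}
and
\begin{equation}\label{eq: trace}
\Delta(uw^L)=2\re\big(\lambda(w)^La(u)\big).
\end{equation}

The proposition follows from two lemmas. The first controls the modulus of $a$ as the impurity moves, and the second deals with its argument.

\begin{lemma}\label{lem: modulus}
There exist finite unions of compact intervals $K_0\subset K\subset\Omega(w)$ and an admissible family $D$ such that:
\begin{itemize}
\item[(a)] $\cN_w(K)\geq1-\kappa$ and $\cN_w(K_0)\geq1-\loss(\gamma)-\kappa$.
\item[(b)] $d(D^0,E)\leq\kappa$ for $E\in K_0$.
\item[(c)] $|a(D^z,E)|\leq e^\kappa|a(D^0,E)|$ for $E\in K$ and $z\in[0,1]$.
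\end{itemize}
\end{lemma}

\begin{lemma}\label{lem: phase}
With $K_0$ and $K$ as above, there exists an admissible family $(Y^z)$ such that $d(Y^0,E)\leq2\kappa$ for $E\in K_0$, and
\[
|\Delta(Y^zw^L,E)|\leq e^\kappa|\Delta(Y^0w^L,E)|+6\kappa
\]
for all $E\in K$, $z\in[0,1]$ and $L\geq1$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop: layer}]
Take $Y=Y^0$ and $w'=Yw^L$, where $L$ is large. Then $|Y|\leq\kappa|w'|$, and (a) holds.

Since $Y^1w^L=wY^0w^{L-1}$, the path $z\mapsto Y^zw^L$ leads from $w'$ to $S^{-p}w'$. Its image under $S^{-jp}$ leads from $S^{-jp}w'$ to $S^{-(j+1)p}w'$. As $p$ and $|w'|$ are coprime, following finitely many of these paths in turn gives a sliding $\gamma'$ of $w'$. Every $\gamma'(t)$ is a cyclic shift of some $Y^zw^L$. A window of length $p$ in $(Y^zw^L)^\infty$ lies in $Y^z$ or in $w^{L+2}$, so (b) follows from admissibility.

The trace $\Delta$ is unchanged by cyclic shifts, and $e^\kappa(2-10\kappa)+6\kappa<2$. By Lemma \ref{lem: phase},
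\[
\G(\gamma')\supset\{E\in K:\ |\Delta(w',E)|\leq2-10\kappa\}.
\]
As $L\to\infty$ we have $\nu_{w'}\to\nu_w$, and so $\cN_{w'}\to\cN_w$ weakly by Fact \ref{fact: usc}. The boundary of $K$ is finite, hence $\cN_{w'}(K)\geq1-2\kappa$ for large $L$. Fact \ref{fact: periodic}.(c) now gives $\loss(\gamma')\leq2\kappa+\sqrt{10\kappa}\leq\eta$, which is (c).

To prove (d), put $\phi_L=\lambda(w)^La(Y)/|a(Y)|$ and
\[
G_L=\{E\in K_0:\ |\im\phi_L(E)|>\sqrt\kappa\}.
\]
The argument of $\lambda(w,\cdot)$ has non-vanishing derivative on $\Omega(w)$. By the Riemann--Lebesgue lemma, $\int_{K_0}\phi_L^j\,d\cN_w\to0$ for every integer $j\neq0$. So $\phi_L$ becomes equidistributed on the unit circle, and for large $L$,
\begin{equation}\label{eq: GL}
\cN_w(\R\setminus G_L)\leq\loss(\gamma)+\kappa+2\sqrt\kappa.
\end{equation}

Let $E\in G_L$. Then $|\im a(w')|>\sqrt\kappa$ and $d(w')=d(Y)\leq2\kappa$. By Fact \ref{fact: disc}.(c), $E\in\Omega(w')$ and $\dist(m(w'),m(w))\leq5\sqrt\kappa$. Let $n=|Y|+jp+i$, with $0\leq j<L$ and $0\leq i<p$. The transfer matrix of the last $|w'|-n$ entries of $w'$ sends $m(S^nw')$ to $m(w')$ and $m(S^iw)$ to $m(w)$. Hence $\dist(m(S^nw'),m(S^iw))\leq5\sqrt\kappa$ as well. The function $\log\im$ is $1$-Lipschitz for $\dist$, so the densities of Fact \ref{fact: periodic}.(b) satisfy
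\[
\rho(S^nw',E)\geq e^{-5\sqrt\kappa}\rho(S^iw,E).
\]
Truncating at $M$, integrating over $G_L$ and summing over these $n$ gives
\[
\ac_M(w')\geq\frac{Lp}{|w'|}\,e^{-5\sqrt\kappa}\big(\ac_M(w)-\cN_w(\R\setminus G_L)\big).
\]
Since $0\leq\ac_M\leq1$, this and \eqref{eq: GL} yield $\ac_M(w')\geq\ac_M(w)-\loss(\gamma)-9\sqrt\kappa$.
\end{proof}

\subsection{The compensator}
Both lemmas use the following device. In a long periodic stretch, a small slowly varying addition to the potential can change the rotation angle, or the logarithm of the expansion, by any prescribed function of $(E,z)$. The price is a factor $\Lambda(E)$ which we do not control but which does not depend on $z$.

\begin{lemma}\label{lem: compensator}
Let $v$ be a word of length $p$, and let $J\subset\R$ be a compact set on which $|\Delta(v,\cdot)|\neq2$. Let $\theta:J\times[0,1]\to\C$ be continuous, real at hyperbolic energies and purely imaginary at elliptic ones, with $\theta(\cdot,0)=\theta(\cdot,1)$. For every $\varepsilon>0$ there exist a mobile family $C$ over $v$ and a function $\Lambda:J\to\C\setminus\{0\}$ such that the following hold for all $E\in J$ and $z\in[0,1]$, with $\Pi=\Pi(v,E)$, $\Lambda=\Lambda(E)$ and $\theta=\theta(E,z)$.
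\begin{itemize}
\item[(a)] $C^z$ is a concatenation of words $v+c$ with $0\leq c\leq\kappa$, the first and last of which equal $v$.
\item[(b)] If $E$ is elliptic for $v$, then $|\Lambda|=1$ and
\[
\big\|A(C^z,E)-\Lambda e^{\theta}\,\Pi-\Lambda^{-1}e^{-\theta}(1-\Pi)\big\|\leq\varepsilon.
\]
\item[(c)] If $E$ is hyperbolic for $v$, then $\big\|\Lambda^{-1}A(C^z,E)-e^{\theta}\,\Pi\big\|\leq\varepsilon$.
\end{itemize}
\end{lemma}

We call $C$ a \textbf{compensator}. The matrix which approximates $A(C^z,E)$ in (b) is a rotation about $m(v,E)$.

\begin{proof}
Write $\lambda=\lambda(v,\cdot)$. Choose $0<\delta\leq\kappa$ such that $|\Delta(v,E-c)|\neq2$ for $E\in J$ and $0\leq c\leq\delta$. For these $c$ let
\[
\ell_c(E)=\log\frac{\lambda(E-c)}{\lambda(E)},
\]
where the branch is continuous in $c$ and $\ell_0=0$. Let $\mathcal C$ be the real Banach space of continuous functions on $J$ which are real at hyperbolic energies and purely imaginary at elliptic ones. Then $\ell_c\in\mathcal C$.

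We claim that the functions $\ell_c$ span a dense subspace of $\mathcal C$. If not, the Hahn--Banach theorem gives a non-zero complex measure $\sigma$ on $J$ with $\int\ell_c\,d\sigma=0$ for all $c\in[0,\delta]$. Put $g=\lambda'/\lambda$ and
\[
G(\zeta)=\int_Jg(E+\zeta)\,d\sigma(E).
\]
This function is analytic on the union of the upper half plane and a neighbourhood of $[-\delta,0]$. Differentiation in $c$ shows that it vanishes on $[-\delta,0]$, so it vanishes identically. On the other hand, $g$ is analytic at infinity, with $g(\zeta)=p/\zeta+O(\zeta^{-2})$. Since $\sigma\neq0$ has compact support, there is a least $n\geq0$ with $\sigma_n=\int E^nd\sigma\neq0$. Taylor's formula gives
\[
G(\zeta)=(-1)^np\,\sigma_n\zeta^{-n-1}+O(|\zeta|^{-n-2})\qquad\text{as }\zeta\to i\infty.
\]
This contradiction proves the claim.

By the claim and a partition of unity on $\R/\Z$, the function $\theta$ is a uniform limit of finite sums of terms $\tau(z)\ell_c(E)$, where $\tau$ is real and continuous and $\tau(0)=\tau(1)$. When compensators are concatenated, their functions $\theta$ add and their factors $\Lambda$ multiply. So it suffices to treat $\theta=\tau(z)\ell_c(E)$.

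Let $N>1+\max|\tau|$ be an integer. Let $\chi_z:\R\to[0,1]$ be the continuous function which is $0$ outside $[0,3N+\tau(z)]$, is $1$ on $[N,2N+\tau(z)]$, and is affine on the two remaining intervals. Define $C^z$ as the concatenation of the words
\[
v+c\,\chi_z(j-z),\qquad j=0,\ldots,4N.
\]
Part (a) is clear, and $\chi_1=\chi_0$ gives $C^1v=vC^0$.

Note that $A(v+cs,E)=A(v,E-cs)$, and that the sequence $\chi_z(j-z)$ has roughness $O(1/N)$ in the sense of Lemma \ref{lem: slow}. By part (b) of that lemma, uniformly in $E$ and $z$,
\begin{equation}\label{eq: compensator}
A(C^z,E)=\Lambda_z\Pi+\Lambda_z^{-1}(1-\Pi)+O(|\Lambda_z|/N),
\end{equation}
where
\[
\Lambda_z=\lambda(E)^{4N+1}\exp\sum_{j\in\Z}h(j-z),\qquad h(x)=\ell_{c\chi_z(x)}(E).
\]
The function $h$ is Lipschitz and compactly supported, and $h'$ has total variation $O(1/N)$. The trapezoidal rule therefore gives
\[
\sum_{j\in\Z}h(j-z)=\int_\R h+O(1/N)=2N\int_0^1\ell_{cs}\,ds+(N+\tau(z))\ell_c+O(1/N).
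\]
Hence $\Lambda_z=\Lambda e^{\theta}(1+O(1/N))$, where
\[
\Lambda=\lambda^{4N+1}\exp\left(2N\int_0^1\ell_{cs}\,ds+N\ell_c\right)
\]
does not depend on $z$. At elliptic energies $|\Lambda|=1$. At hyperbolic energies
\[
\log|\Lambda(E)|\geq4N\min_{0\leq s\leq1}\log|\lambda(E-cs)|,
\]
which tends to infinity uniformly. Parts (b) and (c) follow from \eqref{eq: compensator} for large $N$.
\end{proof}

\subsection{Proving Lemma \ref{lem: modulus}}
We first sort the energies by the time at which they stop being elliptic along the sliding.

\begin{lemma}\label{lem: sorting}
There exist a polynomial sliding $\Gamma$ of $w$ uniformly within $\kappa$ of $\gamma$, an integer $r\geq1$ and disjoint sets $K_0,\ldots,K_r\subset\Omega(w)$, each a finite union of compact intervals, such that:
\begin{itemize}
\item[(a)] $K_0$ and $K=K_0\cup\cdots\cup K_r$ satisfy Lemma \ref{lem: modulus}.(a), and $K_0\subset\G(\Gamma)$.
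\item[(b)] For $1\leq i\leq r$, every $E\in K_i$ is hyperbolic for $\Gamma(i/r)$, and elliptic for $\Gamma(t)$ whenever $0\leq t\leq(i-1)/r$.
\end{itemize}
\end{lemma}

\begin{proof}
By polynomial approximation, choose a polynomial sliding $\Gamma$ at distance less than $\kappa$ from $\gamma$, with $\loss(\Gamma)<\loss(\gamma)+\kappa$. The discriminant of the monic polynomial $\Delta(v,\cdot)^2-4$ is a polynomial in $v$. By Fact \ref{fact: periodic}.(a), it is non-zero when the entries of $v$ are more than $4$ apart from each other. After adding $t(1-t)u$ to $\Gamma(t)$ for a suitable small $u\in\R^p$, we may assume that it is non-zero at $v=\Gamma(1/2)$.

Put $F(t,E)=\Delta(\Gamma(t),E)^2-4$. Then $F=\partial_EF=0$ at only finitely many points. Away from these, the zero set of $F$ is covered by countably many smooth graphs $E=e(t)$, and $\partial_tF$ vanishes on such a graph only where $e'=0$. By Sard's theorem, for almost every $E$ all real zeros of $F(\cdot,E)$ are simple. After discarding countably many more energies, these zeros are also irrational.

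Take such an $E$ in $\Omega(w)\setminus\G(\Gamma)$. As $F(0,E)=F(1,E)<0$, the first positive zero of $F(\cdot,E)$ lies in $(0,1)$, and $F$ is positive just after it. So for all large $r$, the energy $E$ belongs to one of the disjoint open sets
\[
O_{i,r}=\{E:\ F(\cdot,E)<0\text{ on }[0,(i-1)/r],\ \ F(i/r,E)>0\},\qquad1\leq i\leq r.
\]
Since $\cN_w$ is absolutely continuous, the union of these sets with $\G(\Gamma)$ has $\cN_w$-measure greater than $1-\kappa$ when $r$ is large. It remains to choose sufficiently large $K_0\subset\G(\Gamma)$ and $K_i\subset O_{i,r}$.
\end{proof}

For $s,t\in[0,1]$ and $N\geq1$, the \textbf{ramp} from $s$ to $t$ is the family
\[
R^z=\Gamma(s_0)\Gamma(s_1)\cdots\Gamma(s_{N+1}),\qquad s_j=s+(t-s)\,\psi\left(\frac{j-z}N\right),
\]
where $\psi(x)=\min(1,\max(0,x))$. It begins with $\Gamma(s)$, ends with $\Gamma(t)$, and joins the former to the latter. We always take $N$ so large that consecutive words $\Gamma(s_j)$ are within $\kappa$ of each other. The sequence $(s_j)$ has roughness $O(1/N)$. By Lemma \ref{lem: slow}.(a),
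\begin{equation}\label{eq: ramp}
\dist\big(A(R^z)\,m(\Gamma(s)),\,m(\Gamma(t))\big)=O(1/N),
\end{equation}
uniformly in $z$ and on any compact set of energies which are elliptic along $\Gamma$ between $s$ and $t$.

\begin{proof}[Proof of Lemma \ref{lem: modulus}]
Take the sets of Lemma \ref{lem: sorting}, which gives part (a), and put $\varepsilon=\kappa/(r+1)$. We define mobile families $D_{r+1},D_r,\ldots,D_1$ over $w$, in this order.

Let $y=(w_1,\ldots,w_{p-1})$. Since $yw=(Sw)y$, the constant family $y$ joins $Sw$ to $w$, and $A(y)$ sends $m(Sw)$ to $m(w)$. Let $D_{r+1}$ be a ramp from $0$ to $1$ followed by $yw$. It is mobile over $w$, and its length is congruent to $-1$ modulo $p$. By \eqref{eq: ramp}, we may arrange that $d(D_{r+1}^z)\leq\varepsilon$ on $K_0$ for all $z$.

Suppose that $1\leq i\leq r$ and that $D_{i+1}$ has been defined. Put $v=\Gamma(i/r)$ and $K_i^+=K_0\cup K_{i+1}\cup\cdots\cup K_r$. The energies of $K_i^+$ are elliptic for $\Gamma(t)$ whenever $t\leq i/r$. We shall take
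\[
D_i=D_{i+1}B_i,\qquad B_i=R_+CR_-,
\]
where $R_+$ is a ramp from $0$ to $i/r$, $R_-$ is a ramp from $i/r$ to $0$, and $C$ is a compensator over $v$. First fix the ramps, so slow that the left hand side of \eqref{eq: ramp} is at most $\varepsilon/3$ on $K_i^+$.

For $E\in K_i$ the projection $\Pi(v)$ is real, so
\[
M^z=A(R_-^z)\,\Pi(v)\,A(D_{i+1}^zR_+^z)
\]
is a real matrix of rank one. By Fact \ref{fact: disc}.(b), the continuous function $\alpha(E,z)=\tr(\Pi(w)M^z)$ has no zeros on $K_i\times[0,1]$. The joining relations give
\[
A(w)A(R_-^1)=A(R_-^0)A(v),\qquad A(v)A(D_{i+1}^1R_+^1)=A(D_{i+1}^0R_+^0)A(w).
\]
As $\Pi(v)$ commutes with $A(v)$, we get $M^1=A(w)^{-1}M^0A(w)$, and hence $\alpha(E,1)=\alpha(E,0)$. We can therefore apply Lemma \ref{lem: compensator} with $J=K_i\cup K_i^+$ and
\[
\theta=-\log|\alpha|\ \text{ on }K_i,\qquad \theta=0\ \text{ on }K_i^+.
\]
The ramps and $D_{i+1}$ are already fixed, and the accuracy of the compensator is at our disposal. On $K_i$, the number $\Lambda^{-1}a(D_i^z)$ is then as close as we wish to $e^\theta\alpha$, which has modulus $1$. On $K_i^+$, the matrix $A(C^z)$ moves $m(v)$ as little as we wish. So we can choose $C$ such that, for all $z$,
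\begin{equation}\label{eq: excursion}
|a(D_i^z)|\leq e^\varepsilon|a(D_i^0)|\ \text{ on }K_i,\qquad d(B_i^z)\leq\varepsilon\ \text{ on }K_i^+.
\end{equation}

Set $D=D_1$. On $K_0$, \eqref{eq: a and d} and \eqref{eq: excursion} give $d(D^z)\leq(r+1)\varepsilon=\kappa$. This proves (b), and also (c) on $K_0$, since there $1\leq|a(D^z)|\leq e^\kappa$. Now let $E\in K_i$ with $i\geq1$. We have $D=D_iB_{i-1}\cdots B_1$, and $E\in K_j^+$ for every $j<i$. By \eqref{eq: a and d}, appending $B_j^z$ changes $\log|a|$ by at most $\varepsilon/2$. Using this both at $z$ and at $0$, we obtain $|a(D^z)|\leq e^{i\varepsilon}|a(D^0)|$, which proves (c).

It remains to check admissibility. The length of each $B_i$ is a multiple of $p$, and $D^z$ begins and ends with $w$. A window of length $p$ which meets $y$ lies in $(Sw)yw$, so it is a cyclic shift of $w$. The rest of $D^z$ consists of words of length $p$, each within $2\kappa$ of some $\gamma(s)$, and adjacent ones are within $\kappa$ of each other. A window which does not meet $y$ lies in two adjacent words, so it is within $3\kappa$ of a cyclic shift of some $\gamma(s)$.
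\end{proof}

\subsection{Proving Lemma \ref{lem: phase}}
Let $D$ be the family of Lemma \ref{lem: modulus}. As $a$ has no zeros, we can write
\[
a(D^z,E)=q(E,z)\,e^{i\varphi(E,z)}\,a(D^0,E),\qquad (E,z)\in K\times[0,1],
\]
with $q$ and $\varphi$ real and continuous, $0<q\leq e^\kappa$ and $\varphi(E,0)=0$. To cancel $\varphi$ we need to know that it does not wind.

\begin{lemma}\label{lem: winding}
$\varphi(E,1)=0$ for every $E\in K$.
\end{lemma}

\begin{proof}
Fix $E$, and let $\widetilde G$ be the universal covering group of $\SL$. Choose a continuous lift to $\widetilde G$ of the transfer matrices of words of length one. Multiplying, we obtain lifts $\widetilde A(u)$ which depend continuously on the entries of $u$ and satisfy $\widetilde A(uv)=\widetilde A(v)\widetilde A(u)$. From $D^1w=wD^0$ we get
\[
\widetilde A(D^1)=\widetilde A(w)^{-1}\widetilde A(D^0)\widetilde A(w).
\]
The function $M\mapsto\tr(\Pi(w)M)$ has no zeros on $\SL$, so it has a continuous argument $\Phi:\widetilde G\to\R$. Then $\varphi(E,z)=\Phi(\widetilde A(D^z))-\Phi(\widetilde A(D^0))$.

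The group $\SL$ acts continuously on $\widetilde G$ by conjugation. The rotations about $m(w)$ form a connected subgroup which preserves $\tr(\Pi(w)M)$, so they preserve $\Phi$. Since $A(w)$ is such a rotation, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: phase}]
By Lemma \ref{lem: winding}, we may apply Lemma \ref{lem: compensator} with $v=w$, $J=K$ and $\theta=-i\varphi$. Put $Y^z=D^zC^z$. This family is admissible. Since $D$ is already fixed and
\[
a(Y^z)=\tr\big(\Pi(w)A(C^z)A(D^z)\big),
\]
a sufficiently accurate compensator satisfies $d(C^0)\leq\kappa$ and
\[
\big|a(Y^z)-\Lambda\,q(E,z)\,a(D^0)\big|\leq\kappa
\]
for all $E\in K$ and all $z$. The first bound gives $d(Y^0)\leq2\kappa$ on $K_0$. The second, used at $z$ and at $0$, gives
\[
|a(Y^z)-q(E,z)\,a(Y^0)|\leq(1+e^\kappa)\kappa\leq3\kappa.
\]
As $q$ is real and $|\lambda(w)|=1$, the required inequality follows from \eqref{eq: trace}.
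\end{proof}

This completes the proof of Proposition \ref{prop: layer}, and with it that of Theorem \ref{thm: main}.

\section{Appendix: Periodic operators and slowly varying products}

The first statement is Floquet theory, see \cite[Chapter 7]{Te}.

\begin{fact}\label{fact: periodic}
Let $w$ be a word of length $p$ and $\Delta=\Delta(w,\cdot)$.
\begin{itemize}
\item[(a)] For $c\in[-2,2]$, $\Delta-c$ is the characteristic polynomial of the sum of $\diag(w)$ and a Hermitian matrix of norm at most $2$. The set $\Omega(w)$ consists of $p$ intervals, and $\Delta$ maps each of them diffeomorphically onto $(-2,2)$.
\item[(b)] The measure $\mu_{w^\infty}$ is absolutely continuous and is carried by $\Omega(w)$, where its density is $\rho(w,E)=(2\pi\im m(w,E))^{-1}$.
\item[(c)] $\cN_w$ has density $|\Delta'|/(\pi p\sqrt{4-\Delta^2})$ on $\Omega(w)$. Hence, for $0<t<2$,
\[
\cN_w(|\Delta|>2-t)=\tfrac2\pi\arccos(1-t/2)\leq\sqrt t.
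\]
\item[(d)] For $\im\zeta>0$, and also for large $|\zeta|$, the matrix $A(w,\zeta)$ has a unique eigenvalue $\lambda(w,\zeta)$ of modulus greater than $1$. It is analytic, and equals $\zeta^p(1+O(1/\zeta))$ at infinity. Together with its spectral projection $\Pi(w,\zeta)$, it continues analytically from the upper half plane across every real $E$ with $|\Delta(E)|\neq2$. At hyperbolic energies $\lambda$ is real and $|\lambda|>1$, and at elliptic energies $|\lambda|=1$.
\end{itemize}
\end{fact}

\begin{fact}\label{fact: usc}
Let $I$ be a compact interval. On $I^\Z$, the map $x\mapsto\mu_x$ is weakly continuous and $\ac_M$ is upper semicontinuous.
\end{fact}

\begin{proof}
The measures $\mu_x$ are supported in one compact set, and each moment is a polynomial in finitely many coordinates. This gives the first claim. For the second, $\ac_M(x)$ is the mass of the minimum of the measures $\mu_x$ and $M\,dE$. By regularity,
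\[
\ac_M(x)=\inf_g\left(\int(1-g)\,d\mu_x+M\int g\,dE\right),
\]
where $g$ ranges over the compactly supported continuous functions from $\R$ to $[0,1]$. This is an infimum of continuous functions of $x$.
\end{proof}

\begin{fact}\label{fact: disc}
Let $E\in\Omega(w)$ and $m=m(w,E)$. Let $M$ be a real $2\times2$ matrix and $a=\tr(\Pi(w,E)M)$.
\begin{itemize}
\item[(a)] $\tr M=2\re a$. If $\det M=1$ and $d=\dist(m,Mm)$, then $|a|=\cosh(d/2)$.
\item[(b)] If $M$ has rank one, then $a\neq0$.
\item[(c)] If $\det M=1$ and $|\im a|>\sinh(d/2)$, then $|\tr M|<2$, and the fixed point of $M$ is at distance at most $2\operatorname{artanh}\big(\sinh(d/2)/|\im a|\big)$ from $m$.
\end{itemize}
\end{fact}

\begin{proof}
Let $e$ span the range of $\Pi(w,E)$, so that $\bar e$ spans its kernel. In the basis $(e,\bar e)$ we have $M=\left(\begin{smallmatrix}a&b\\ \bar b&\bar a\end{smallmatrix}\right)$ for some $b$, and $\det M=|a|^2-|b|^2$. This gives (b) and the formula for the trace.

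When $\det M=1$, the change of basis turns $M$ into the map $\zeta\mapsto(a\zeta+b)/(\bar b\zeta+\bar a)$ of the unit disc, with $0$ corresponding to $m$ or to $\bar m$. Hence $|a|=\cosh(d/2)$ and $|b|=\sinh(d/2)$. If $|\im a|>|b|$, then $|\re a|<1$. For $b=0$ the fixed point is $0$. Otherwise, the two roots of $\bar b\zeta^2-2i(\im a)\zeta-b$ have product of modulus $1$ and sum of modulus $2|\im a|/|b|$. So one of them has modulus at most $|b|/|\im a|$.
\end{proof}

The last lemma is a discrete form of the adiabatic theorem \cite{Ka}; a related estimate is used in \cite{Av}. For a sequence $s_0,\ldots,s_n$, put $h_j=s_{j+1}-s_j$ if $0\leq j<n$ and $h_j=0$ for all other $j\in\Z$. Its \textbf{roughness} is
\[
\omega=\sum_{j\in\Z}\left(h_j^2+|h_{j+1}-h_j|\right).
\]

\begin{lemma}\label{lem: slow}
Let $\Gamma:[0,1]\to\R^p$ be polynomial, and let $J\subset\R$ be compact, with $|\Delta(\Gamma(s),E)|\neq2$ on $[0,1]\times J$. For $E\in J$, let $\lambda(s)$ be an eigenvalue of $A(\Gamma(s),E)$ with $|\lambda(s)|\geq1$ which is continuous in $s$, and let $\Pi(s)$ be its spectral projection. For a sequence $s_0,\ldots,s_n\in[0,1]$ of roughness $\omega$, put
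\[
M=A\big(\Gamma(s_0)\cdots\Gamma(s_n),E\big),\qquad\Lambda=\prod_{j=0}^n\lambda(s_j).
\]
The following hold as $\omega\to0$, with constants depending only on $\Gamma$ and $J$.
\begin{itemize}
\item[(a)] If $E$ is elliptic along $\Gamma$, then $\dist\big(M\,m(\Gamma(s_0)),m(\Gamma(s_n))\big)=O(\omega)$.
\item[(b)] If $s_n=s_0$, then $M=\Lambda\Pi(s_0)+\Lambda^{-1}(1-\Pi(s_0))+O(\omega|\Lambda|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $A(\Gamma(s))=P(s)\Theta(s)P(s)^{-1}$ with $\Theta=\diag(\lambda,\lambda^{-1})$. The two eigenvalues stay a fixed distance apart. So we can take $P$ smooth in $s$, with $P$, $P^{-1}$, $P'$ and $P''$ bounded uniformly in $E$. After multiplying $P$ on the right by a suitable diagonal matrix, we may also assume that $X=P^{-1}P'$ has zero diagonal. There is then an off-diagonal matrix $Z(s)$, uniformly bounded together with its derivative, which solves $\Theta Z-Z\Theta=X\Theta$.

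Put $s_{n+1}=s_n$ and $Q_j=P(s_j)(1+h_jZ(s_j))$. Since $|h_j|\leq\omega$, these matrices have bounded inverses for small $\omega$. We have
\begin{align*}
P(s_{j+1})^{-1}P(s_j)&=1-h_jX(s_j)+O(h_j^2),\\
h_{j+1}Z(s_{j+1})&=h_jZ(s_j)+O\big(h_j^2+|h_{j+1}-h_j|\big).
\end{align*}
By the choice of $Z$, the terms of first order in $h_j$ cancel in the product
\[
Q_{j+1}^{-1}A(\Gamma(s_j))Q_j=\Theta(s_j)+e_j,
\]
and $\|e_j\|=O(h_j^2+h_{j+1}^2+|h_{j+1}-h_j|)$. Thus $\sum_j\|e_j\|=O(\omega)$. Since $\|\Theta(s_j)\|=|\lambda(s_j)|\geq1$, the product of the matrices $\Theta(s_j)+e_j$ differs from $\diag(\Lambda,\Lambda^{-1})$ by at most $|\Lambda|(\exp\sum_j\|e_j\|-1)$. Consequently,
\[
M=P(s_n)\diag(\Lambda,\Lambda^{-1})P(s_0)^{-1}+O(\omega|\Lambda|),
\]
which gives (b). In the elliptic case $|\Lambda|=1$, and one column of $P(s)$, the same for all $s$, is proportional to $(m(\Gamma(s)),1)$. This gives (a).
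\end{proof}

\begin{thebibliography}{99}

\bibitem{Av} A.~Avila. On the Kotani--Last and Schr\"odinger conjectures. \emph{J. Amer. Math. Soc.}, 28:579--616, 2015.

\bibitem{AS} J.~Avron and B.~Simon. Almost periodic Schr\"odinger operators. I. Limit periodic potentials. \emph{Comm. Math. Phys.}, 82:101--120, 1981.

\bibitem{BD} R.~Burton and M.~Denker. On the central limit theorem for dynamical systems. \emph{Trans. Amer. Math. Soc.}, 302:715--726, 1987.

\bibitem{Ch} R.~V. Chacon. Weakly mixing transformations which are not strongly mixing. \emph{Proc. Amer. Math. Soc.}, 22:559--562, 1969.

\bibitem{DLS} D.~Damanik, L.~Li, and N.~Strungaru. Almost periodicity properties arising from the Sodin--Yuditskii theory. arXiv:2610.36403, 2026.

\bibitem{DY} D.~Damanik and P.~Yuditskii. Counterexamples to the Kotani--Last conjecture for continuum Schr\"odinger operators via character-automorphic Hardy spaces. \emph{Adv. Math.}, 293:738--781, 2016.

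\bibitem{DS} E.~I. Dinaburg and Ya.~G. Sinai. The one-dimensional Schr\"odinger equation with a quasiperiodic potential. \emph{Funct. Anal. Appl.}, 9:279--289, 1975.

\bibitem{Ka} T.~Kato. On the adiabatic theorem of quantum mechanics. \emph{J. Phys. Soc. Japan}, 5:435--439, 1950.

\bibitem{KV} Z.~Kosloff and D.~Voln\'y. Stable CLT for deterministic systems. arXiv:2211.03448, 2022.

\bibitem{Ko} S.~Kotani. Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators. In \emph{Stochastic Analysis (Katata/Kyoto, 1982)}, pages 225--247. North-Holland, 1984.

\bibitem{Pa} K.~R. Parthasarathy. On the category of ergodic measures. \emph{Illinois J. Math.}, 5:648--656, 1961.

\bibitem{Re} C.~Remling. The absolutely continuous spectrum of Jacobi matrices. \emph{Ann. of Math.}, 174:125--171, 2011.

\bibitem{Si} B.~Simon. Kotani theory for one dimensional stochastic Jacobi matrices. \emph{Comm. Math. Phys.}, 89:227--234, 1983.

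\bibitem{SY} M.~Sodin and P.~Yuditskii. Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions. \emph{J. Geom. Anal.}, 7:387--435, 1997.

\bibitem{Te} G.~Teschl. \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, volume~72 of \emph{Mathematical Surveys and Monographs}. Amer. Math. Soc., 2000.

\bibitem{Va} T.~VandenBoom. Reflectionless discrete Schr\"odinger operators are spectrally atypical. \emph{Comm. Math. Phys.}, 359:499--514, 2018.

\bibitem{VY} A.~Volberg and P.~Yuditskii. Kotani--Last problem and Hardy spaces on surfaces of Widom type. \emph{Invent. Math.}, 197:683--740, 2014.

\bibitem{Vo} D.~Voln\'y. Invariance principles and Gaussian approximation for strictly stationary processes. \emph{Trans. Amer. Math. Soc.}, 351:3351--3371, 1999.

\bibitem{YZ} J.~You and Q.~Zhou. Simple counter-examples to Kotani--Last conjecture via reducibility. \emph{Int. Math. Res. Not.}, 2015(19):9450--9455, 2015.

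\end{thebibliography}

\end{document}
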